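\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}

\newtheorem{tm}{Theorem}
\newtheorem{lem}[tm]{Lemma}
\newtheorem{prop}[tm]{Proposition}
\newtheorem{cor}[tm]{Corollary}
\newtheorem{df}[tm]{Definition}
\newtheorem{rem}[tm]{Remark}

\begin{document}

\title{Torsion points and Tamagawa numbers of Jacobians over the rationals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how large a prime $p$ has to be, in terms of the dimension, before a rational point of order $p$ on an abelian variety over $\Q$ forces $p$ to divide the Tamagawa product. Reduction modulo $2$ gives an exponential threshold. We show that no polynomial threshold exists, even for absolutely simple semistable Jacobians and even if finitely many exceptions are allowed in each dimension. For every large prime $p$ we construct infinitely many such Jacobians, of one dimension bounded by a fixed power of $\log p$, that have a rational point of order $p$ and Tamagawa product prime to $p$. The bound on the dimension is best possible apart from the exponent.
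\end{abstract}
\textbf{Keywords} Torsion points, Jacobians, Tamagawa numbers

\section{Introduction.}

Let $A$ be an abelian variety of dimension $g$ over $\Q$. The Mordell--Weil group $A(\Q)$ is finitely generated, so its torsion subgroup is finite. For a prime $\ell$, the Tamagawa number $c_\ell(A)$ is the number of $\F_\ell$-rational components of the fibre at $\ell$ of the N\'eron model of $A$, and we put $c(A)=\prod_\ell c_\ell(A)$. In the conjecture of Birch and Swinnerton-Dyer, $c(A)$ is divided by the order of the torsion subgroup, and one would like to know when cancellation has to occur.

For elliptic curves, Mazur \cite{Maz} proved that the order of a rational torsion point has no prime factor above $7$. Together with work of Lorenzini \cite{Lor1} this gives the following.

\begin{tm}\label{known}
Only finitely many elliptic curves $E$ over $\Q$ have a rational point of prime order $p\geq 5$ with $p\nmid c(E)$.
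\end{tm}

Lorenzini also studies the problem over number fields and for abelian surfaces \cite{Lor1,Lor2}. In arbitrary dimension, reduction modulo $2$ shows that a rational point of prime order $p>(1+\sqrt2)^{2g}$ forces $p\mid c(A)$. This uses one place only, and it leaves open whether there is a global reason for cancellation at much smaller $p$. The direct analogue of Theorem \ref{known} would say that $p\mid c(A)$ whenever $p>2g+1$, apart from finitely many simple $A$ in each dimension. A weaker form would replace $2g+1$ by some polynomial in $g$.

The modular Jacobians $J_1(q)$, with $q$ prime, have large cuspidal torsion, and their Tamagawa product is $1$ by a theorem of Conrad, Edixhoven and Stein \cite{CES}. They give one variety for each level, and one does not get to choose the order of the torsion. Families with prescribed torsion were constructed by Flynn \cite{Fly} and Lepr\'evost \cite{Lep1,Lep2}, and more recently by Suluyer and Sadek \cite{SS1,SS2}. These reach every order up to $3g$ and certain orders quadratic in $g$, with no condition on the Tamagawa numbers.

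Here we show that both forms of the analogue are false. For every sufficiently large prime $p$ there are infinitely many absolutely simple semistable Jacobians over $\Q$, all of the same dimension
$$g\leq(\log p)^{3100},$$
that have a rational point of order $p$ and Tamagawa product prime to $p$ (Theorem \ref{main}). They can be chosen to have good reduction at any given finite set of primes. So the exponential threshold cannot be lowered to $\exp(g^{o(1)})$. We have not tried to optimize the exponent, and we do not determine its true value.

As with the cuspidal group of a modular curve, the torsion point comes from a unit on an affine curve whose divisor at infinity is divisible by $p$. In Section 2 we reduce the existence of such a unit to one congruence between reciprocals, and in Section 3 we solve that congruence in very small integers. In Section 4 we show that the resulting family has a smooth member over every prime field. This lets us control the reduction at all primes at once in Section 5.

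\section{Constructing curves with a point of given order.}

Let $p$ be an odd prime. To a sequence of integers $h_0,\ldots,h_{M+1}$, with $M\geq1$, we attach the numbers
$$d_k=h_{k+1}-2h_k+h_{k-1}\quad(1\leq k\leq M),$$
$$a=h_0-\sum_{k=1}^M kd_k,\qquad b=h_1-h_0,\qquad v=h_{M+1}-h_M=b+\sum_{k=1}^M d_k .$$
Comparing initial values and second differences, we find
\begin{equation}\label{hk}
h_k=a+bk+\sum_{j=1}^M d_j\max(j,k).
\end{equation}

\begin{df}
The sequence is admissible for $p$ if $a,b\geq10$, $h_{M+1}<p$, each $d_k$ is positive and prime to $h_k$, and
\begin{equation}\label{cong}
\sum_{k=0}^{M-1}\frac1{h_kh_{k+1}}+\frac1{h_Mv}\equiv0\pmod p .
\end{equation}
\end{df}

An admissible sequence is positive and increasing, so the $h_k$, the $d_k$ and $v$ are all prime to $p$. Fix such a sequence and put
$$Q=\prod_{j=1}^M\left(y+y^{-1}-x^j-x^{-j}\right)^{d_j}
=\prod_{j=1}^M\left(\frac{(y-x^j)(y-x^{-j})}{y}\right)^{d_j}.$$
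Let $\cG$ be the affine space over $\Z$, with coordinates $c_{ij}$, of Laurent polynomials
\begin{multline*}
G=(x^a+x^{-a})(y^b+y^{-b})+x^{a-1}+x^{1-a}+y^{b-1}+y^{1-b}+y^{b-2}\\
+\sum_{|i|\leq a-2,\ |j|\leq b-3}c_{ij}x^iy^j .
\end{multline*}
Our curves are given by the equation $GQ=1$.

\begin{lem}\label{model}
There is a flat projective family over $\cG$ of geometrically connected curves $C_G$, of arithmetic genus at most $4h_0v$, such that $C_G$ contains the curve $GQ=1$ in $\Gm^2$ as a dense open subset. The family is smooth at every point outside this subset.
\end{lem}
\begin{proof}
The Newton polygon of $GQ-1$ does not depend on $G$. It lies in $[-h_0,h_0]\times[-v,v]$, the coefficients at its vertices are $\pm1$, and its edges have normals $(\pm1,0)$, $(0,\pm1)$ and $(\pm1,\pm k)$ for $1\leq k\leq M$. Take the closure of $GQ=1$ in the toric surface of this polygon. It is a relatively ample relative Cartier divisor that avoids the torus-fixed points. Its fibres are therefore geometrically connected, and their arithmetic genus is the number of interior lattice points of the polygon.

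We examine the boundary. Near the boundary divisor with normal $(1,0)$, which is given by $x=0$, the equation reads
$$\left(y^b+y^{-b}+x+O(x^2)\right)\left(\pm1+O(x)\right)=x^{h_0}.$$
At a solution with $x=0$ the derivative with respect to $x$ is $\pm1$, so the family is smooth there. The normals $(-1,0)$ and $(0,\pm1)$ are treated in the same way.

Near the divisor with normal $(1,k)$ we use the coordinates $x$ and $w=yx^{-k}-1$. By (\ref{hk}) the equation is
$$w^{d_k}\,\theta(x,w)=x^{h_k},$$
where $\theta(0,w)$ is, up to sign, a power of the unit $1+w$. The only boundary point is $x=w=0$. Choose integers with $\alpha d_k-\beta h_k=1$. Then $x'=x\theta^\beta$ and $w'=w\theta^\alpha$ are \'etale coordinates at this point, and the equation becomes $w'^{\,d_k}=x'^{\,h_k}$. This is a constant unibranch singularity, and the substitution
\begin{equation}\label{param}
x'=\tau^{d_k},\qquad w'=\tau^{h_k}
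\end{equation}
resolves it over the whole base. We do the same for the other normals $(\pm1,\pm k)$ and obtain the required family.
\end{proof}

\begin{prop}\label{torsion}
If $G\in\cG(\Q)$ and $C_G$ is smooth, then the Jacobian of $C_G$ has a rational point of order $p$.
\end{prop}
\begin{proof}
Define elements of $\F_p$, for $0\leq k\leq M$, by
$$\varepsilon_k=\sum_{i<k}\frac1{h_ih_{i+1}},\qquad
\sigma_k=\varepsilon_k(h_{k+1}-h_k)+\frac1{h_k}.$$
For $1\leq k\leq M$ one has
$$\sigma_{k-1}=\varepsilon_kh_k-\varepsilon_{k-1}h_{k-1}=\varepsilon_k(h_k-h_{k-1})+\frac1{h_k},$$
and hence $\sigma_k-\sigma_{k-1}=\varepsilon_kd_k$. Condition (\ref{cong}) says that $\sigma_M=0$, so $\sigma_i=-\sum_{j>i}\varepsilon_jd_j$. Summing over $i<k$ gives
\begin{equation}\label{kernel}
\varepsilon_kh_k+\sum_{j=1}^M\varepsilon_jd_j\min(j,k)=0 .
\end{equation}

Choose integers $e_j\equiv\varepsilon_jd_j\pmod p$ and let
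$$u=\prod_{j=1}^M\left(\frac{y-x^j}{x^jy-1}\right)^{e_j}.$$
This function has no zero or pole on the affine curve, where $Q\neq0$. It also has none at the boundary points with normals $(\pm1,0)$ and $(0,\pm1)$. By (\ref{param}), its order at the boundary point with normal $(1,k)$ is
$$e_kh_k+d_k\sum_{j=1}^M e_j\min(j,k),$$
which is divisible by $p$ because of (\ref{kernel}). Each of the substitutions $x\mapsto x^{-1}$ and $y\mapsto y^{-1}$ inverts $u$, so the orders at the points with normals $(\pm1,\pm k)$ agree up to sign. Thus $\operatorname{div}u=pD$ for a rational divisor $D$ of degree zero.

It remains to see that $D$ is not principal. Put $f=GQ$. The construction of the curve and of $D$ applies equally to $f=\lambda$, over $\Q[\lambda^{\pm1}]$. Over the open set where this family is smooth, the class of $D$ is a section of the $p$-torsion of the relative Jacobian, which is finite \'etale. If the class were zero at $\lambda=1$, it would be zero on the generic fibre, whose function field is $\Q(x,y)$. We would then have
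$$u=\varphi(f)\,u_1^p,\qquad \varphi\in\Q(\lambda),\quad u_1\in\Q(x,y).$$
The Newton polygon of $G$ is a rectangle, so $G$ is not divisible by $y-x$ or by $xy-1$. Hence $f$ vanishes to order exactly $d_1$ along both of these curves, while $u$ has orders $e_1$ and $-e_1$ along them. This forces $2e_1\equiv0\pmod p$, which is false since $e_1\equiv d_1/(h_0h_1)$.
\end{proof}

\begin{rem}
Up to a unit, the sum in (\ref{cong}) is a minor of the Laplacian of a weighted cycle. Such minors occur in Raynaud's description of component groups \cite[Section 9.6]{BLR}, and the computation of the $\varepsilon_k$ is the usual one for a cycle. The relevant degenerations of $f=\lambda$ are at $\lambda=0$ and $\lambda=\infty$. We take $\lambda=1$ so that neither is met modulo any prime.
\end{rem}

\section{Small genus for a given prime}

We now look for an admissible sequence whose terms are bounded by a power of $\log p$. Sums of reciprocals of such small integers modulo $p$ were studied by Croot \cite{Cro}, and we also use characters of $\F_p$. Our additional difficulty is that convexity confines each $h_k$ to a short interval.

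From now on $p$ is sufficiently large, and implied constants are absolute. Let $L$ be the least odd integer exceeding $2\log p$, and put
$$M=2L^5,\qquad w_i=L^{32+i}\ \ (0\leq i\leq31),\qquad K=\prod_{i=0}^{31}(w_i-2),\qquad R=20LK .$$
Note that $K\sim L^{1520}$. For $0\leq k\leq M+1$ let
$$n_k=M^6+M^3k+k^2,\qquad I_k=[\,Rn_k,\ Rn_k+R/5\,].$$

\begin{lem}\label{spread}
Each $I_k$ contains a set $\cH_k$ of at most $33L$ odd integers such that, for every $\xi\in\F_p^*$,
$$\left|\frac1{|\cH_k|}\sum_{h\in\cH_k}\exp\left(\frac{2\pi i\,\xi\bar h}{p}\right)\right|\leq1-\frac2{33L^3},$$
where $\bar h$ is the inverse of $h$ modulo $p$.
\end{lem}
\begin{proof}
Let $m$ run through the $L$ consecutive odd integers starting at $20Ln_k+1$. All of them are less than $L^{32}$. Let $\cH_k$ consist of the odd integers
$$Km\qquad\text{and}\qquad\frac{Kmw_i}{w_i-2}\quad(0\leq i\leq31).$$
The first exceeds $Rn_k$ by at most $R/10$, and the second exceeds the first by at most $3K$. So $\cH_k\subset I_k$. The reciprocals of the two numbers differ by $2/(Kmw_i)$.

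Let $r_{m,i}$ be the integer of least absolute value congruent to $2\xi/(Kmw_i)$ modulo $p$. We claim that $|r_{m,i}|\geq p/(2L)$ for some $m$ and $i$. Suppose not. Then $Lr_{m,i+1}$ and $r_{m,i}$ are congruent and of absolute value below $p/2$, so they are equal. It follows that $|r_{m,31}|<p/(2L^{32})$. The integers $m\,r_{m,31}$ therefore have absolute value below $p/2$, and they are all congruent to $2\xi/(Kw_{31})$. So they are one and the same nonzero integer, which is divisible by every $m$. Every odd number up to $L$ divides some $m$, so this integer has absolute value at least $e^{(1+o(1))L}>p$. This contradiction proves the claim.

Two terms of the exponential sum thus have arguments at least $\pi/L$ apart. Their sum has absolute value at most $2\cos(\pi/(2L))\leq2-2/L^2$, and the lemma follows.
\end{proof}

\begin{prop}\label{exists}
There is a sequence admissible for $p$ with $h_k\in I_k$ for all $k$. As $p\to\infty$ it satisfies
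\begin{equation}\label{sizes}
a\sim h_0\asymp L^{1551},\qquad b\sim v\asymp L^{1536}.
\end{equation}
\end{prop}
\begin{proof}
Any choice of integers $h_k\in I_k$ gives $R\leq d_k\leq3R$, $b\sim RM^3$ and $h_0\sim RM^6$. This implies (\ref{sizes}) and the inequalities required for admissibility. We have to arrange (\ref{cong}) and the conditions
\begin{equation}\label{gcd}
\gcd(h_k,\ h_{k-1}+h_{k+1})=1\qquad(1\leq k\leq M).
\end{equation}

Fix any odd $h_0\in I_0$ and any $h_{M+1}\in\cH_{M+1}$. For $k=2,4,\ldots,M$ in turn, we choose $h_k\in I_k$ so that
\begin{itemize}
\item $h_k$ is prime to $h+h'$ for all $h\in\cH_{k-1}$ and $h'\in\cH_{k+1}$;
\item $h_{k-2}+h_k$ is prime to all elements of $\cH_{k-1}$.
\end{itemize}
These conditions involve at most $L^3$ primes. They exclude one residue class modulo $2$ and at most two classes modulo each of the other primes. Since $|I_k|>L^{1500}$, Brun's sieve \cite[Chapter 2]{HR} leaves $\gg|I_k|/(\log L)^2$ integers after sifting by the primes below $L^4$. The remaining primes remove $O(|I_k|/L)$ integers. So the choice is possible.

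Now (\ref{gcd}) holds however we choose $h_k\in\cH_k$ for the $L^5$ odd indices $k<M$. As a function of these choices, the left side of (\ref{cong}) is
$$\beta+\sum_{k<M,\ k\text{ odd}}\frac{\beta_k}{h_k},\qquad
\beta_k=\frac{h_{k-1}+h_{k+1}}{h_{k-1}h_{k+1}},$$
with $\beta\in\F_p$ fixed. Each $\beta_k$ is nonzero in $\F_p$, because $0<h_{k-1}+h_{k+1}<p$. By orthogonality of characters and Lemma \ref{spread}, the proportion of choices for which this expression vanishes is at least
$$\frac1p-\left(1-\frac2{33L^3}\right)^{L^5}\geq\frac1p-e^{-2L^2/33}>0.\qedhere$$
\end{proof}

For the rest of the paper we use the sequence given by Proposition \ref{exists}.

\section{The method of Poonen for the curves $C_G$}

Let $U\subset\Gm^2$ be the open set $Q\neq0$, and put $F=G-1/Q$. By Lemma \ref{model}, the singular points of $C_G$ are the points of $U$ at which $F$ and its partial derivatives $F_x$ and $F_y$ vanish.

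We need a smooth member over $\F_\ell$ for every $\ell$. We use Poonen's closed point sieve \cite{Poo}, including his device of adding an $\ell$-th power in order to change the values of a function without changing its derivatives. His theorem lets the degree grow with $\ell$ fixed. Here the degrees are fixed, and uniformity in $\ell$ comes from the fact that $a$ is much larger than $v$.

\begin{prop}\label{smooth}
If $p$ is sufficiently large, then for every prime $\ell$ there is a $G\in\cG(\F_\ell)$ such that $C_G$ is smooth.
\end{prop}
\begin{proof}
Choose $G\in\cG(\F_\ell)$ uniformly at random. We sort the singular points $(x_0,y_0)$ by the degree $e$ of $x_0$ over $\F_\ell$. All terms $o(1)$ below tend to zero as $p\to\infty$, uniformly in $\ell$.

Suppose first that $e\leq a-2$, and put $q=\ell^e$. The random part of $G$ involves $2a-3\geq2e$ consecutive powers of $x$. Hence the coefficients of $y^j$, $|j|\leq b-3$, in $G(x_0,y)$ and in $G_x(x_0,y)$ are independent and uniform in $\F_q$.

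If $y_0$ has degree at most $b-3$ over $\F_q$, it follows that $(F,F_x,F_y)$ is uniformly distributed at the closed point $z$ defined by $(x_0,y_0)$. So $z$ is singular with probability $\ell^{-3\deg z}$. The total contribution of such points is at most
$$\sum_{n\geq1}\frac{\ell^{2n}}{n}\,\ell^{-3n}\leq\log2 .$$

The Laurent polynomial $(GQ-1)(x_0,y)$ is nonzero and has at most $v$ distinct multiple roots. Since $v<2(b-2)$, they include at most one conjugacy class of degree at least $b-2$ over $\F_q$. Given $G(x_0,y)$, the probability that $F_x$ vanishes on this class is at most $q^{2-b}$. Summing over $x_0$ gives at most $\sum_{e\geq1}\ell^{e(3-b)}=o(1)$.

We turn to $e>a-2$. We first show that the critical set $F_x=F_y=0$ in $U$ is finite with probability $1-o(1)$. For any $x_0\neq0$, the expansion of $F(x_0,y)$ at $y=\infty$ contains the terms $y^{b-1}+y^{b-2}$, so $F_y(x_0,y)$ is not identically zero. The curve $F_y=0$ therefore has $O(v)$ geometric components, all of which dominate the $x$-line. It does not depend on $c(x)=\sum_ic_{i0}x^i$. Fix the other coefficients of $G$. Then $F_x$ vanishes on a given component for at most one value of the derivative $c'(x)$, and this derivative is uniform among at least $\ell^{a-2}$ values. The critical set is thus infinite with probability $O(v\ell^{2-a})=o(1)$.

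Now write $G=G^*+s(x)^\ell$, where $G^*\in\cG(\F_\ell)$ is uniform and $s\in\F_\ell[x]$ is an independent uniform polynomial of degree at most $r=\lfloor(a-2)/\ell\rfloor$. This does not change the distribution of $G$, and the critical set depends only on $G^*$. If it is finite, B\'ezout's theorem on $\mathbb P^1\times\mathbb P^1$, applied to $Q^2F_x$ and $Q^2F_y$, shows that it has $O(h_0v)$ geometric points. By (\ref{sizes}), it contains $O(v)$ closed points with $e>a-2$. At each of these the map $s\mapsto s(x_0)^\ell$ is injective, so $F$ vanishes there with probability at most
$$\ell^{-(r+1)}\leq\frac1{\ell(r+1)}<\frac1{a-2}.$$
These points contribute $O(v/a)=o(1)$.

Altogether $C_G$ is singular with probability at most $\log2+o(1)<1$.
\end{proof}

\section{Torsion and the Tamagawa product}

We first select a pencil in $\cG$ that has mild degenerations and has a smooth member modulo every prime.

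\begin{lem}\label{pencil}
There are $G_0,G_1\in\cG(\Z)$ such that the curves $C_t=C_{G_0+t(G_1-G_0)}$ have the following properties.\\
(a) For every prime $\ell$, at least one of $C_0$ and $C_1$ is smooth modulo $\ell$.\\
(b) The $t\in\C$ for which $C_t$ is singular are the roots of a separable polynomial $\Delta\in\Z[t]$ with $1\leq\deg\Delta<p$. Each singular $C_t$ is irreducible and has one singular point, a node. The total space of the pencil is smooth over $\C$.\\
(c) The Jacobian of the geometric generic fibre has endomorphism ring $\Z$.
\end{lem}
\begin{proof}
Work over $\C$. The monomials that vary in $\cG$ separate $2$-jets at any point of $U$, and $1$-jets at any two points. By the usual dimension count, the singular members form an irreducible hypersurface $\mathcal D\subset\cG$, whose general member has a single node and no other singularity. That member is irreducible by Bertini's theorem. Indeed, the linear system spanned by the functions $F$ singular at a given point of $U$ has no other base point, and it maps $U$ to a surface.

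A general line in $\cG$ is therefore a Lefschetz pencil with irreducible fibres and at least one singular fibre. Choose a general $G_0\in\cG(\Z)$. Its curve has singular reduction at finitely many primes. By Proposition \ref{smooth} and the Chinese remainder theorem, the $G_1\in\cG(\Z)$ with smooth reduction at all these primes contain a full congruence class. Such a class is Zariski dense, so we may choose $G_1$ in it to make the line general.

The singular points of the fibres are isolated solutions $(x,y,t)$ of three equations of degree $O(h_0)$. There are $O(h_0^3)$ of them, which is less than $p$ by (\ref{sizes}). This proves (a) and (b).

For (c) we use the classical theory of Lefschetz pencils \cite[Chapter 3]{Voi}. The monodromy group on $H_1(C_t,\Q)$ is generated by the transvections in the vanishing cycles. Since $\mathcal D$ is irreducible, these cycles form one orbit up to sign. The orthogonal complement of their span consists of invariant classes. The total space is a rational surface, so this complement is zero by the global invariant cycle theorem \cite[Th\'eor\`eme 4.1.1]{Del}. A nonzero invariant subspace of $H_1(C_t,\C)$ thus pairs nontrivially with some vanishing cycle, hence contains it, and hence contains all of them. So the monodromy is absolutely irreducible.

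An endomorphism of the geometric generic Jacobian commutes with a nonzero power of each transvection, and therefore with the transvection itself. It is consequently a scalar.
\end{proof}

We can now prove the main result.

\begin{tm}\label{main}
For every sufficiently large prime $p$ there is an integer $g\leq(\log p)^{3100}$ with the following property. For any finite set $\Sigma$ of primes there are infinitely many curves of genus $g$ over $\Q$, with Jacobians $J$ pairwise non-isogenous over $\overline\Q$, such that\\
(i) $J(\Q)$ contains a point of order $p$;\\
(ii) $J$ is semistable, and has good reduction at the primes in $\Sigma$;\\
(iii) every geometric component group of the N\'eron model of $J$ has order less than $p$, and in particular $p\nmid c(J)$;\\
(iv) $\operatorname{End}(J_{\overline\Q})=\Z$, and in particular $J$ is absolutely simple.
\end{tm}
\begin{proof}
Take the pencil of Lemma \ref{pencil}, and let $J_t$ be the Jacobian of a smooth fibre $C_t$. By Lemma \ref{model} and (\ref{sizes}), the genus $g$ of the smooth fibres satisfies
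$$g\leq4h_0v\ll L^{3087},$$
so $g\leq(\log p)^{3100}$. Proposition \ref{torsion} gives (i) for all $t\in\Z$ with $\Delta(t)\neq0$.

Lemma \ref{pencil}(b) spreads out over $\Z[1/S]$ for some finite set $S\supset\Sigma\cup\{2\}$ of primes. That is, for $\ell\notin S$ the polynomial $\Delta$ is separable of the same degree modulo $\ell$, the singular fibres are those over its roots, and each of them is geometrically irreducible with one node. At the node the family is given, \'etale locally, by $XY=\Delta(t)$.

Let $t\in\Z$ with $\Delta(t)\neq0$, let $\ell\notin S$, and put $n=\operatorname{ord}_\ell\Delta(t)$. If $n=0$, then $J_t$ has good reduction at $\ell$. If $n>0$, then the geometric special fibre of the minimal regular model of $C_t$ is a cycle of $n$ reduced components. In that case $J_t$ is semistable at $\ell$, with toric rank one and geometric component group $\Z/n\Z$ \cite[Sections 9.2 and 9.6]{BLR}.

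Choose a prime $\ell_1\notin S$ modulo which $\Delta$ has a root; there are infinitely many. By Lemma \ref{pencil}(a) there is an arithmetic progression of integers $t$, with modulus $\ell_1^2\prod_{\ell\in S}\ell$, on which $C_t$ has good reduction at all primes of $S$ and $\operatorname{ord}_{\ell_1}\Delta(t)=1$. For $t$ in this progression (ii) holds. Also (iii) holds, provided that $\ell^p\nmid\Delta(t)$ for all $\ell\notin S\cup\{\ell_1\}$.

Put $\delta=\deg\Delta$, so $\delta<p$. For each such $\ell$, the last condition excludes at most $\delta$ classes modulo $\ell^p$. If $1\leq t\leq T$, only $O_\Delta(T^{\delta/p})$ primes have to be considered. The proportion of the progression that is excluded is therefore at most
$$\delta\sum_\ell\ell^{-p}+o(1)\qquad(T\to\infty),$$
which is less than $1$. Thus (i), (ii) and (iii) hold for a set of integers $t$ of positive lower density.

By Masser's specialization theorem \cite{Mas}, the integers $t$ at which the geometric endomorphism ring is larger than the generic one have density zero. By Lemma \ref{pencil}(c), we can therefore satisfy (iv) as well.

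Finally, $J_t$ has positive toric rank at $\ell_1$. So it is not isogenous over $\overline\Q$ to any abelian variety with good reduction at $\ell_1$. Repeating the construction, each time with $\ell_1$ larger than all bad primes of the Jacobians already obtained, gives infinitely many isogeny classes.
\end{proof}

The dimension in Theorem \ref{main} is of the right shape.

\begin{cor}
Let $\gamma(p)$ be the least dimension of an abelian variety $A$ over $\Q$ that has a rational point of order $p$ and satisfies $p\nmid c(A)$. For all sufficiently large primes $p$,
$$\frac{\log p}{2\log(1+\sqrt2)}\leq\gamma(p)\leq(\log p)^{3100}.$$
The same bounds hold if one asks for infinitely many absolutely simple $A$ of the same dimension.
\end{cor}
\begin{proof}
The upper bound is Theorem \ref{main}. For the lower bound, let $A$ have dimension $g$. A rational point of odd prime order $p$ keeps its order in the fibre at $2$ of the N\'eron model. If $p\nmid c_2(A)$, its reduction lies in the identity component. That is a connected commutative algebraic group of dimension $g$ over $\F_2$, so it has at most $(1+\sqrt2)^{2g}$ rational points.
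\end{proof}

\begin{rem}
If $\Delta(t)$ is squarefree away from $S$ for some $t$ in the progression above, then $c(J_t)=1$. We do not prove that such $t$ exist, since $\Delta$ has large degree. The method also gives no information in a fixed small dimension, such as for abelian surfaces.
\end{rem}

\begin{thebibliography}{99}

\bibitem{BLR} S. Bosch, W. L\"utkebohmert and M. Raynaud, \emph{N\'eron Models}, Springer, 1990.

\bibitem{CES} B. Conrad, B. Edixhoven and W. Stein, \emph{$J_1(p)$ has connected fibers}, Doc. Math. \textbf{8} (2003).

\bibitem{Cro} E. S. Croot, \emph{On some questions of Erd\H{o}s and Graham about Egyptian fractions}, Mathematika \textbf{46} (1999).

\bibitem{Del} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES \textbf{40} (1971).

\bibitem{Fly} E. V. Flynn, \emph{Sequences of rational torsions on abelian varieties}, Invent. Math. \textbf{106} (1991).

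\bibitem{HR} H. Halberstam and H.-E. Richert, \emph{Sieve Methods}, Academic Press, 1974.

\bibitem{Lep1} F. Lepr\'evost, \emph{Torsion sur des familles de courbes de genre $g$}, Manuscripta Math. \textbf{75} (1992).

\bibitem{Lep2} F. Lepr\'evost, \emph{Sur une conjecture sur les points de torsion rationnels des jacobiennes de courbes}, J. Reine Angew. Math. \textbf{473} (1996).

\bibitem{Lor1} D. Lorenzini, \emph{Torsion and Tamagawa numbers}, Ann. Inst. Fourier \textbf{61} (2011).

\bibitem{Lor2} D. Lorenzini, \emph{Torsion and exceptional units}, Acta Arith.

\bibitem{Mas} D. Masser, \emph{Specializations of endomorphism rings of abelian varieties}, Bull. Soc. Math. France \textbf{124} (1996).

\bibitem{Maz} B. Mazur, \emph{Modular curves and the Eisenstein ideal}, Publ. Math. IH\'ES \textbf{47} (1977).

\bibitem{Poo} B. Poonen, \emph{Bertini theorems over finite fields}, Ann. of Math. \textbf{160} (2004).

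\bibitem{SS1} H. Suluyer and M. Sadek, \emph{Rational torsion on hyperelliptic Jacobian varieties}, arXiv:2410.14454.

\bibitem{SS2} H. Suluyer and M. Sadek, \emph{Quadratic torsion orders on Jacobian varieties}, arXiv:2410.14455.

\bibitem{Voi} C. Voisin, \emph{Hodge Theory and Complex Algebraic Geometry II}, Cambridge University Press, 2003.

\end{thebibliography}

\end{document}
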